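\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\Ot}{\tilde O}
\newcommand{\En}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\lo}{x_{\mathrm{lo}}}
\newcommand{\hi}{x_{\mathrm{hi}}}

\title{Deterministic Fully Dynamic Graph Sparsification\\ with a Linear Number of Edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{sparsifier} of a weighted graph $G$ is a sparse reweighted subgraph in which every cut, and more generally every value of the Laplacian quadratic form, is within a factor of $(1\pm\epsilon)$ of its value in $G$. The known algorithms that maintain a sparsifier quickly under edge insertions and deletions are randomized and keep $n\,\mathrm{polylog}\,n$ edges. We remove both the randomness and the logarithms. For $n$-vertex graphs with polynomial weights and any fixed $\epsilon$, our results are as follows.
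\begin{itemize}
\item For every fixed $\delta>0$, a deterministic algorithm maintains a sparsifier with $O(n)$ edges in $O(n^\delta)$ amortized time per update. To our knowledge, a linear number of edges was not known at this speed even with randomization.
\item The same algorithm maintains a sparsifier with $O(n\log n)$ edges in $n^{o(1)}$ amortized time per update.
\item Both results come from two general theorems. The first bounds the norm of a signed matrix by explicit polynomials in the signs, of close to linear total size. The second shows that every sparsifier of a low-degree expander can be repaired locally after deletions.
\end{itemize}
\end{abstract}

\section{Introduction}

The \emph{Laplacian} $L_G$ of an undirected graph $G$ with edge weights $w_e$ is defined by $x^TL_Gx=\sum_{e=uv}w_e(x_u-x_v)^2$. If $x$ is the indicator vector of a set of vertices, this is the weight of a cut. A reweighted subgraph $H$ is an \emph{$\epsilon$-sparsifier} of $G$ if
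\[
(1-\epsilon)L_G\preceq L_H\preceq(1+\epsilon)L_G .
\]

Bencz\'ur and Karger~\cite{BK} showed that a random sample of $O(n\log n/\epsilon^2)$ edges can preserve all cuts. Spielman and Teng~\cite{ST} and Spielman and Srivastava~\cite{SS} extended sampling to the whole quadratic form. Hariharan and Panigrahi~\cite{HP} (see also~\cite{FHHP}) placed several sampling rules in one framework, and lowered the running time for cuts to $O(m)$ plus a term nearly linear in $n$, where $m$ is the number of edges. They remarked that all efficient algorithms were Monte Carlo. The best possible size is attained by a deterministic but slow algorithm.

\begin{theorem}[Batson--Spielman--Srivastava~\cite{BSS}]\label{thm:bss}
Every weighted multigraph on $p$ vertices has, for every $\alpha\in(0,1]$, an $\alpha$-sparsifier with $O(p/\alpha^2)$ edges. It can be computed deterministically in time polynomial in $1/\alpha$ and the size of the graph.
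\end{theorem}

\noindent
With randomization this size can be reached in nearly linear time~\cite{LS}. Without it, Chuzhoy et al.~\cite{CGL} obtained an approximation factor of $n^{o(1)}$ in almost linear time. Li and Vaughn~\cite{LV} recently obtained the factor $(1\pm\epsilon)$, with $n\epsilon^{-2}\,\mathrm{polylog}\,n$ edges, in time $m^{1+o(1)}+n^2\,\mathrm{poly}(\log n,1/\epsilon)$.

In many applications the graph changes, and the changes depend on the sparsifier. Abraham et al.~\cite{ADK} maintain an $\epsilon$-sparsifier in polylogarithmic time per update, provided that the updates are fixed in advance. Bernstein et al.~\cite{BBG} allow adaptive updates at the price of a polylogarithmic approximation factor. Probst Gutenberg, Yeh and Z\"ocklein~\cite{PYZ} have just removed that price. All three algorithms are randomized, and all three keep $n\,\mathrm{polylog}\,n$ edges.

\subsection{Our Results}

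\paragraph{Dynamic Sparsification.}
Our main result combines determinism, linear size and fast updates.

\begin{theorem}\label{thm:main}
For every $\delta>0$ there are a constant $C$ and a deterministic algorithm with the following guarantee. Let $G$ be a simple graph on $n$ vertices, initially empty, that undergoes insertions and deletions of edges with weights in $[1,n^{\lg n}]$. Let $(\lg n)^{-1/2}\le\epsilon\le1/2$. The algorithm explicitly maintains an $\epsilon$-sparsifier of $G$ with at most $n\epsilon^{-C}$ edges, in $O(n^\delta)$ amortized time per update.
\end{theorem}

\noindent
The algorithm is uniform in $\delta$. For fixed $\epsilon$, letting $\delta$ tend to zero slowly enough gives $O(n\log n)$ edges and update time $n^{o(1)}$. Inserting the edges one at a time also gives a deterministic static algorithm. The theorem does not give the optimal dependence $\epsilon^{-2}$, a worst-case time bound, or the polylogarithmic update time of~\cite{PYZ}.

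\paragraph{Signing without Randomness.}
To halve a graph, one looks for edge signs that make a signed matrix small~\cite{BL,RR}. Derandomizing this through a trace takes quadratic time. We instead square the matrix a bounded number of times. Before each squaring we form small groups of entries whose column indices agree in one more digit. The matrix then stays sparse and ends up diagonal (Theorem~\ref{thm:cert}). The bucketing is modeled on the parity learning algorithm of Blum, Kalai and Wasserman~\cite{BKW}. The squaring is the Cauchy--Schwarz trick used to refute random formulas~\cite{FGK}.

\paragraph{Repairing a Sparsifier.}
The algorithm of~\cite{PYZ} controls an additive error on expanders. Converting it to a relative error loses a power of the conductance, so this approach needs polylogarithmic degrees. We show that an arbitrary sparsifier of an expander can be faded gradually into the original graph around the deleted edges (Theorem~\ref{thm:repair}). The resulting error does not depend on the conductance. The proof bounds the commutator of a slowly varying cutoff with the projection onto gradients, as in localization arguments in analysis. It also uses the random-walk expansion of this projection, as in~\cite{KM}.

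\paragraph{Roadmap.}
Section~\ref{sec:frame} states the two general theorems and gives a simple application. Section~\ref{sec:proofs} proves them. Section~\ref{sec:static} constructs linear-size sparsifiers of static graphs. Section~\ref{sec:dyn} gives the dynamic algorithm in two steps and proves Theorem~\ref{thm:main}.

\section{The Framework}\label{sec:frame}

Fix an integer $r\ge200$, and assume that $n$ is large in terms of $r$. Let $N=n^3$, let $q$ be the least power of two with $q^{r-1}\ge N$, and put
\[
h=\lceil q^{1/r}\rceil,\qquad \gamma=\frac{2^{-r}}{4r},\qquad \ell=\lceil\lg N\rceil^2 .
\]
Thus $q=n^{\Theta(1/r)}$. All graphs below have at most $n^2$ edges and at most $N$ non-isolated vertices. Running times count arithmetic operations. Constants in $O(\cdot)$ are absolute, while $\Ot(\cdot)$ hides a power of $\log n$ that may depend on $r$. In particular, $\Ot(1)\le q^c$ for any $c>0$ that depends only on $r$.

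We describe a reweighting by \emph{multipliers} $y_e\ge0$ on the edges, and write $\|z\|_y^2=\sum_ey_ez_e^2$. We often use \emph{Schur's test}: $\|M\|^2$ is at most the largest absolute row sum of $M$ times its largest absolute column sum.

\begin{theorem}[Chuzhoy et al.~\cite{CGL}]\label{thm:decomp}
Given an unweighted multigraph with $m$ edges, a deterministic algorithm partitions its vertices so that at most $m/4$ edges join different parts and each part induces a graph of conductance at least $(\log m)^{-O(r^2)}$. Its running time is $m^{1+O(1/r)+o(1)}(\log m)^{O(r^2)}$.
\end{theorem}

\noindent
For us the time is $mq^{O(1)}$, and the conductance is at least a fixed $\phi$ with $1/\phi=\Ot(1)$. An \emph{expander} is an unweighted loopless multigraph of conductance at least $\phi$. By Cheeger's inequality, an expander with degrees $d_v$ satisfies $\min_c\sum_vd_v(x_v-c)^2\le2\phi^{-2}x^TLx$. Put $T=\lceil100\phi^{-2}\ln N\rceil=\Ot(1)$.

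Polynomials are multilinear in $\pm1$ variables, and are given as lists of monomials with repetitions allowed. The \emph{mass} of a polynomial is the sum of the absolute values of the listed coefficients. The \emph{influence} of a variable is the same sum over the monomials that contain it. The following pessimistic-estimator bound (compare~\cite{Rag}) is proved in the appendix.

\begin{lemma}\label{lem:bal}
Suppose that at most $N^2$ polynomials have no constant terms, mass at most $1$ and influences at most $\iota$. In linear time we can find signs at which all of them have absolute value $O(\sqrt\iota\log N)$.
\end{lemma}

\begin{definition}
A \emph{term} $\tau$ has a row and a column in $\{0,\dots,N-1\}$, a value $\chi_\tau=c_\tau\prod_{e\in I_\tau}s_e$ with $|c_\tau|\le1$, and a distinguished variable in $I_\tau$ called its \emph{marker}. A list of terms in at most $N$ variables is a \emph{$d$-system} if the following hold.
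\begin{description}
\item[(S1)] Each row and each column has at most $d$ terms.
\item[(S2)] Each term has at most $\ell$ variables, and each variable occurs in at most $\ell d$ terms.
\item[(S3)] In any row or column, at most $d/q^4$ terms have the same marker.
\end{description}
The \emph{matrix} $M(s)$ of the system has as its $(u,v)$ entry $1/d$ times the sum of the values of the terms with row $u$ and column $v$.
\end{definition}

\begin{theorem}\label{thm:cert}
Given a $d$-system, we can compute, in time $q^{O(1)}$ per term, polynomials $f_v$ with no constant terms and mass at most $1$ such that
\[
M(s)^TM(s)\preceq q^{-8\gamma}\diag\bigl(4r+hf_v(s)\bigr)\qquad\text{for all signs }s.
\]
If a variable occurs in $o$ terms, then its influences on all the $f_v$ sum to at most $2^ro/d$.
\end{theorem}

\begin{theorem}\label{thm:repair}
Let $X$ be an expander of maximum degree at most $\Delta$. Let the multipliers $y$ define an $\alpha$-sparsifier of $X$, where $\alpha\le1$, and let $J\le T$ be a positive integer. While edges are added to an initially empty set $B$, we can maintain multipliers $y'$, initially equal to $y$, such that
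\begin{itemize}
\item each $y'_e$ lies between $y_e$ and $1$, and $y'_e=1$ for $e\in B$;
\item $y'$ defines an $O(\alpha+1/J)$-sparsifier of $X\setminus B$.
\end{itemize}
After $\Ot(|E(X)|)$ preprocessing, the total time and the total number of changes to $y'$ are at most $\Delta|B|\,T^{O(J)}$.
\end{theorem}

\subsection{A Simple Algorithm for Additive Error}

Our first use of Theorem~\ref{thm:cert} is for graphs of large degree.

\begin{lemma}\label{lem:add}
Let $F$ be an unweighted loopless multigraph of maximum degree at most $\Delta\le N$, and let $K\le\Delta/q^4$ be a power of two. In time $q^{O(1)}$ per edge we can find $H\subseteq F$ with $|H|\le|F|/K$ and $\|KL_H-L_F\|\le q^{-\gamma}\Delta$.
\end{lemma}

\begin{proof}
Consider a multigraph of maximum degree at most $\Delta'$, where $\Delta'\ge q^4$. Each edge $e=uv$ gives terms of value $s_e$ at $(u,u)$ and $(v,v)$, and terms of value $-s_e$ at $(u,v)$ and $(v,u)$. They form a $2\Delta'$-system with matrix $L_s/(2\Delta')$, where $L_s$ is the Laplacian with edge weights $s_e$. Each variable occurs in four terms. Hence the $f_v$ have influences $\Ot(q^{-4})$, and Lemma~\ref{lem:bal} makes all $|f_v|\le1/h$. Theorem~\ref{thm:cert} then gives $\|L_s\|\le2\Delta'q^{-2\gamma}$.

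Start with $F_0=F$, and let $F_{i+1}$ be the smaller of the two sign classes of $F_i$. Then $2L_{F_{i+1}}-L_{F_i}=\pm L_s$. We claim that $\|2^iL_{F_i}-L_F\|\le4i\Delta q^{-2\gamma}$ for $i\le\lg K$. The bound for $i$ shows that $F_i$ has maximum degree at most $\Delta'=2\Delta/2^i$, and this gives the bound for $i+1$. Take $H=F_{\lg K}$.
\end{proof}

\section{Proofs of the Framework Theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:cert}]
We first build nested partitions of the indices. Let $p_e(v)$ be $1/d$ times the number of terms with column $v$ and marker $e$. Then $p_e(v)\le q^{-4}$ and $\sum_vp_e(v)\le\ell$. For a set $S$ of indices, apply Lemma~\ref{lem:bal} to the linear forms $\ell^{-1}\sum_{v\in S}p_e(v)\sigma_v$. The signs $\sigma_v$ split $S$ into two sets, each of $p_e$-weight at most $p_e(S)/2+\Ot(q^{-2})$ for every $e$. After $2\lg q$ rounds of splitting we have a partition $\cP_1$ into at most $q^2$ parts, each of $p_e$-weight $\Ot(q^{-2})$ for every $e$. For $1\le j<r$, obtain $\cP_{j+1}$ by splitting each part of $\cP_j$ according to the $j$th base-$q$ digit. The parts of $\cP_r$ are singletons.

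We now construct terms of levels $0,\dots,r$, where level $0$ is the given system. Put $d_j=dh^j$ and $\ell_j=2^j\ell$. Let $M_j$ be the matrix of the level-$j$ terms, scaled by $1/d_j$. Level $j$ will have these properties.
\begin{enumerate}
\item[(a)] Each row and column has at most $d_j$ terms. Each term has at most $\ell_j$ variables, one of which is its marker.
\item[(b)] At most $\Ot(q^{-2})d_j$ terms have a given marker and a column in a given part of $\cP_1$.
\item[(c)] If $j\ge1$, then $M_j$ is symmetric, and the row and column of each term lie in the same part of $\cP_j$.
\end{enumerate}

A \emph{bucket} consists of the level-$j$ terms with a given row and with a column in a given part of $\cP_{j+1}$. While a bucket has ungrouped terms with $2h\ell_j$ different markers, pick one term for each of these markers. Draw an arc from $\tau$ to $\tau'\ne\tau$ if the marker of $\tau'$ lies in $I_\tau$. The out-degrees are less than $\ell_j$, so the underlying graph can be colored greedily with $2\ell_j$ colors. We therefore find $h$ of these terms with no arc between them, and we declare them a \emph{group}.

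Few terms are left over. At level $0$, a row has at most $q^2$ buckets, and each keeps at most $2h\ell d/q^4$ ungrouped terms by (S3). At level $j\ge1$, a row has at most $q$ buckets by (c), and each keeps $\Ot(hq^{-2})d_j$ ungrouped terms by (b). In both cases a row has at most $d_j/h$ ungrouped terms.

For every ordered pair $\tau\ne\tau'$ in a group, create a term of level $j+1$. Its row is $\col(\tau)$, its column is $\col(\tau')$, its value is $\chi_\tau\chi_{\tau'}$, and its marker is that of $\tau'$. This marker does not cancel in the product, since it is not in $I_\tau$. Each grouped term is the first member of $h-1$ pairs and the second member of $h-1$ pairs. Hence (a)--(c) persist. Also, the number of terms containing a given variable grows by a factor of at most $2h$.

Write $M_j=M'+M''$ for the grouped and ungrouped terms. Schur's test gives $\|M''\|^2\le1/h$. A row has at most $d_j/h$ groups, so Cauchy--Schwarz gives
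\[
\|M'x\|^2\le\frac1{d_{j+1}}\sum_{\text{groups }g}\Bigl(\sum_{\tau\in g}\chi_\tau x_{\col(\tau)}\Bigr)^2\le x^TM_{j+1}x+\frac{\|x\|^2}h .
\]
Therefore $M_j^TM_j\preceq2M_{j+1}+(4/h)I$. Let $a_j=(4/h)^{2^{j-r}}$, so that $a_{j+1}=a_j^2\ge4/h$ for $j<r$. For $1\le j<r$,
\[
\frac{M_j}{a_j}\preceq\frac I2+\frac{M_j^2}{2a_j^2}\preceq I+\frac{M_{j+1}}{a_{j+1}} .
\]
Chaining these inequalities gives
\[
M_0^TM_0\preceq2M_1+a_1I\preceq a_1\bigl(2rI+\tfrac h2M_r\bigr).
\]
We have $a_1\le2q^{-8\gamma}$. By (c), $M_r$ is diagonal, and we let $f_v$ be its entries. The claims about constant terms and mass follow from (a). The claim about influence follows from the growth factor $2h$. Since $h^r\le2q$, the time is $q^{O(1)}$ per original term.
\end{proof}

For Theorem~\ref{thm:repair} we need a weak form of expander pruning~\cite{SW}. Let $X$ be an expander with degrees $d_u$, degree matrix $D$ and adjacency matrix $A$. Let $P=(I+D^{-1}A)/2$ be its lazy random walk. All eigenvalues of $P$ but one lie in $[0,1-\phi^2/4]$, so their $T$th powers are at most $N^{-25}$. Fix \emph{charges} $c_e\ge1$ with $\sum_{e\ni u}c_e\le3d_u$ for all $u$. For a set $B$ of edges, define
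\[
b_B(u)=\frac1{d_u}\sum_{e\in B,\ e\ni u}c_e,\qquad \eta_B=\sum_{t<T}P^tb_B .
\]
Then $\eta_B\le3T$. Moreover, $\eta_B(u)$ bounds the probability that a $T$-step lazy walk from $u$ traverses an edge of $B$.

\begin{lemma}\label{lem:watch}
Let $0<\theta\le1$. As $B$ grows, we can maintain a growing set $B^+\supseteq B$ such that $\eta_B\le\theta$ at both ends of every edge outside $B^+$, and $c(B^+)\le7T^2c(B)/\theta$. After $O(T|E(X)|)$ preprocessing, the total time is $O(T^3c(B)/\theta)$.
\end{lemma}

\begin{proof}
Let $g_0=0$. For $1\le t\le T$, let $g_t$ be $b_B+Pg_{t-1}$ rounded down to a multiple of $\theta/T$ in each coordinate. These vectors increase with $B$, and $0\le\eta_B-g_T\le\theta$. Let $B^+$ consist of $B$ and all edges that meet $Z=\{u:g_T(u)>0\}$.

The degrees are stationary for $P$, so $\sum_ud_ug_t(u)\le2Tc(B)$. It follows that $\sum_{u\in Z}d_u\le2T^2c(B)/\theta$, which gives the bound on $c(B^+)$. We store the unrounded values. Whenever $g_t(u)$ increases, we update those that depend on it in time $O(d_u)$. This happens at most $g_t(u)T/\theta$ times, and summing over $u$ and $t$ gives the time bound.
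\end{proof}

\begin{lemma}\label{lem:poin}
Let $U=\{u:\eta_B(u)\le1/8\}$. For every vector $x$ there is a number $\bar x$ with
\[
\sum_{u\in U}d_u(x_u-\bar x)^2\le4T^2\,x^TL_{X\setminus B}\,x .
\]
\end{lemma}

\begin{proof}
Let $\bar x$ be a median of $x$ under the stationary distribution, and let $u\in U$. The vertices $v$ with $|x_v-x_u|\ge|x_u-\bar x|$ have stationary probability at least $1/2$. After $T$ steps, a walk from $u$ is within total variation distance $1/8$ of the stationary distribution. So with probability at least $1/4$ it ends at such a vertex and avoids $B$. By Cauchy--Schwarz, $(x_u-\bar x)^2$ is at most $4T$ times the expected sum of the squared changes of $x$ along the steps outside $B$. Multiply by $d_u$ and sum over $u$. By stationarity, each of the $T$ steps contributes at most $x^TL_{X\setminus B}\,x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:repair}]
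Weighted degrees under $y$ are at most $2d_u$. So $c_e=1+y_e$ are valid charges, and $c_e\le3\Delta$. Use Lemma~\ref{lem:watch} with $\theta=T^{-20}$ to maintain $B_0=B$ and $B_{j+1}=B_j^+$ for $0\le j\le J$. The \emph{level} of an edge is the least $j$ such that it lies in $B_j$, or $J+2$ if there is none. For an edge $e$ of level $j$, put
\[
\psi_e=\psi_j=\frac{\max(j-2,0)}J,\qquad y'_e=1+\psi_e^2(y_e-1).
\]
Levels only decrease, so the bounds on time and changes follow from Lemma~\ref{lem:watch}. It remains to bound the error.

Let $\nabla$ be the oriented edge--vertex incidence matrix, and call the vectors $\nabla x$ \emph{gradients}. Let $\Pi$ be the orthogonal projection onto gradients. For a vector $z$ on the edges, let $z_j$ be its restriction to level $j$. We claim that
\begin{equation}\label{eq:far}
\|(\Pi z_j)_i\|_c\le2\sqrt{T\theta}\,\|z_j\|\qquad\text{whenever }|i-j|\ge2 .
\end{equation}
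Put $\Pi_T=\frac12\sum_{t<T}\nabla P^tD^{-1}\nabla^T$. Its eigenvalues on gradients are $1-\lambda^T$, where $\lambda$ ranges over the nontrivial eigenvalues of $P$, and it vanishes on their orthogonal complement. Hence $\|\Pi-\Pi_T\|\le N^{-25}$. Entrywise, $|\Pi_T|$ is at most the symmetric matrix $Q=\frac12\sum_{t<T}|\nabla|P^tD^{-1}|\nabla|^T$. For every edge $e$ and edge set $B'$,
\[
\sum_{e'\in B'}c_{e'}Q(e,e')=\frac12\sum_{u\in e}\eta_{B'}(u).
\]
This is at most $3T$ always. It is at most $\theta$ if $B'\subseteq B_k$ and $e\notin B_{k+1}$. By Cauchy--Schwarz,
\[
\|(\Pi_Tz_j)_i\|_c^2\le\Bigl(\max_{e\text{ of level }i}\ \sum_{e'\text{ of level }j}Q(e,e')\Bigr)\Bigl(\max_{e'\text{ of level }j}\ \sum_{e\text{ of level }i}c_eQ(e,e')\Bigr)\|z_j\|^2 .
\]
One of the two maxima is at most $\theta$, and the other is at most $3T$. This proves~\eqref{eq:far}.

Now fix $x$, and put $\En=x^TL_{X\setminus B}\,x$. Take $U$ and $\bar x$ from Lemma~\ref{lem:poin}. Replace $x_u$ by $\bar x$ for all $u\notin U$, and let $z$ be the gradient of the new vector. Then $\|z\|^2\le8T^2\En$. Outside $B_1$ we have $z=\nabla x$, so $\sum_{j\ge2}\|z_j\|^2\le\En$. Writing $\psi z$ for the coordinatewise product, the error that we must bound is
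\[
\sum_e(y'_e-1)(\nabla x)_e^2=\|\psi z\|_y^2-\|\psi z\|^2 .
\]

Let $v=\Pi(\psi z)$. This is a gradient with $\|v\|^2\le\En$. Since $\Pi z=z$,
\[
(v-\psi z)_i=(\Pi o_i)_i+\sum_{j:\,|i-j|\ge2}(\psi_j-\psi_i)(\Pi z_j)_i,\qquad\text{where }o_i=\sum_{j=i\pm1}(\psi_j-\psi_i)z_j .
\]
The vectors $o_i$ involve only the $z_j$ with $j\ge2$, because $\psi_0=\psi_1=\psi_2$. Hence $\sum_i\|o_i\|^2\le2\En/J^2$. Each $\Pi o_i$ is a gradient, so $\|\Pi o_i\|_c^2\le3\|o_i\|^2$. The vectors $(\Pi o_i)_i$ have disjoint supports, so their sum has $c$-norm at most $\sqrt{6\En}/J$. By~\eqref{eq:far}, the other terms have total $c$-norm at most $(J+3)^2\cdot2\sqrt{T\theta}\cdot3T\sqrt\En\le\sqrt\En/J$.

Thus $\|v-\psi z\|_c\le4\sqrt\En/J$. The $c$-norm dominates both $\|\cdot\|$ and $\|\cdot\|_y$. The error is therefore within $O(\En/J)$ of $\|v\|_y^2-\|v\|^2$, which is at most $\alpha\En$ in absolute value.
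\end{proof}

\section{Linear-Size Sparsifiers of Static Graphs}\label{sec:static}

This section proves the static result to which we will apply Theorem~\ref{thm:repair}.

\begin{theorem}\label{thm:static}
There is a constant $C_1=C_1(r)\ge1$ with the following property. Given $\alpha\in(0,1/2]$ and an unweighted multigraph with $p$ vertices and at most $q^7p$ edges, we can compute an $\alpha$-sparsifier with at most $p\alpha^{-C_1}$ edges in time $q^{O(1)}$ per edge.
\end{theorem}

\subsection{Halving a Graph of Bounded Degree}

We first control several systems at once.

\begin{lemma}\label{lem:three}
Consider three systems on the same variables. Suppose that each is a $d$-system for some $d=q^{O(1)}$, has a symmetric matrix, and has at most $d/q^4$ terms in each position. In time $q^{O(1)}$ per term we can find signs for which all three matrices have norm at most $q^{-\gamma}$.
\end{lemma}

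\begin{proof}
For each system, let $\mu(v,u)$ be $1/d$ times the number of terms in position $(v,u)$. Take $f_v$ from Theorem~\ref{thm:cert}, and put $g_u=\sum_v\mu(v,u)f_v$. These polynomials have mass at most $1$ and influences at most $2^r\ell q^{-4}$. So Lemma~\ref{lem:bal} makes $|g_u|\le1/h$ for all $u$ in all three systems. Theorem~\ref{thm:cert} implies that $4r+hf_v\ge0$. Since $(Mx)_v^2\le\sum_u\mu(v,u)x_u^2$,
\[
\|M^2x\|^2\le q^{-8\gamma}\sum_v(4r+hf_v)(Mx)_v^2\le q^{-8\gamma}\sum_u(4r+hg_u)x_u^2\le q^{-4\gamma}\|x\|^2 .\qedhere
\]
\end{proof}

Let $\Delta_0\le\Delta\le q$, where $\Delta_0$ is a large constant depending on $r$. Let $k$ be the least integer with $\Delta^k\ge q^{40}$, and put $\rho=2\Delta^{-1/4}$ and $\kappa=\gamma/123$. Then $\Delta^k\le q^{41}$ and $\rho^k\le q^{-8}$. By the choice of $\Delta_0$, each factor $2^{O(k)}$ below is at most $q^{\gamma/4}$. Call a multigraph \emph{locally sparse} if, for every $j\le3k$, any two vertices (equal or not) are joined by at most $(\rho\Delta)^j$ walks of length $j$.

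\begin{lemma}\label{lem:sign}
Let $H$ be an unweighted, loopless, locally sparse multigraph with degrees $d_v\in[\Delta/64,\Delta]$. In time $q^{O(1)}$ per edge we can find edge signs $\sigma$ whose signed Laplacian $L_\sigma$ satisfies, for all $x$,
\[
|x^TL_\sigma x|\le O(\Delta^{-\kappa})\,x^TL_Hx+q^{-\gamma/4}\sum_vd_vx_v^2 .
\]
\end{lemma}

\begin{proof}
\emph{Variables.} Let $t=\lceil\sqrt\Delta\rceil$. Using Euler tours, partition the edges into trails with at most two trail ends at each vertex. Divide the interior visits along each trail into windows of $t$ consecutive visits, ignoring a last incomplete window. Divide the interior visits to each vertex into at most $t$ slots of size at most $t$. The visits in windows form a bipartite multigraph between windows and slots. Its maximum degree is at most $t$, and every window has degree $t$. One color class of a proper $t$-edge-coloring, computed by~\cite{COS}, selects one visit in each window and at most one in each slot. Cut the trails at these visits.

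Now each trail has at most $2t$ edges, and each vertex has at most $2t+2$ trail ends. Give each trail $\pi$ a variable $s_\pi$, and sign its edges alternately $s_\pi,-s_\pi,\dots$. For every choice of the variables, the signs at each vertex sum to $O(\sqrt\Delta)$ in absolute value.

Let $W$, $W_\sigma$ and $Y$ be the adjacency matrix, the signed adjacency matrix and $L_\sigma$, each multiplied on both sides by $\diag(d_v)^{-1/2}$. Then $\|Y\|\le\|W_\sigma\|+O(\Delta^{-1/2})$. Write $Y=\sum_\pi s_\pi Y_\pi$ and $\Sigma=\sum_\pi Y_\pi^2$. We will choose the variables so that
\begin{equation}\label{eq:three}
\|W_\sigma^{3k}\|,\quad\|W^kYW^k\|,\quad\|W^k(Y^2-\Sigma)W^k\|\quad\le\quad2^{O(k)}q^{-\gamma}.
\end{equation}

\emph{Three systems.} Expand each product as a sum over walks. A step of $W$ or $W_\sigma$ has at most $\Delta$ choices. A step of $Y$ chooses an incident edge and one of its ends, so it has at most $2\Delta$ choices. In the third product, the two steps of $Y$ lie on different trails. Each step has a coefficient of absolute value at most $64/\Delta$. So each product is $2^{O(k)}$ times the matrix of a list of terms satisfying (S1), with $d=\Delta^{3k}$, $2\Delta^{2k+1}$ and $4\Delta^{2k+2}$ respectively.

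A given edge is used in a given step by at most $2d/\Delta$ terms, which gives (S2). Local sparsity, applied to the last $k$ steps, shows that each position has at most $\rho^kd\le d/q^4$ terms.

In the second and third products, let the marker be the trail of the first step of $Y$. For a term to have marker $\pi$, the first $k$ steps from its row, and also from its column, must end within distance one of $\pi$. So a row or column has at most $(2t+1)(\Delta+1)\rho^kd\le d/q^4$ such terms. This is (S3).

For the first product we use the following bound. Let $1\le j\le3k$, and fix a vertex and a trail. The number of walks of length $j$ from that vertex whose last step lies on that trail is at most
\begin{equation}\label{eq:hit}
4t(\rho\Delta)^{j-1}\le(\rho\Delta)^j .
\end{equation}
Call a walk of length $3k$ \emph{good} if one of the steps $k+1,\dots,2k$ lies on a trail used by no other step. Let the first such trail be its marker. By~\eqref{eq:hit}, a row or column has at most $k\rho^kd\le d/q^4$ good walks with a given marker. Goodness is invariant under reversal, so the good walks form a system with a symmetric matrix.

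In a walk that is not good, each of the $k$ middle indices is an endpoint of an interval $[i,i']$, with $i<i'$, such that steps $i$ and $i'$ lie on the same trail. A minimal subfamily of these intervals that covers the middle indices splits into two families of disjoint intervals. One of the two covers at least $k/2$ indices, and so has $\sum(i'-i)\ge k/4$. A family of disjoint intervals is determined by its set of endpoints, so there are at most $8^k$ families. Apply~\eqref{eq:hit} to the intervals of a family in order. We find that at most $8^k\rho^{k/4}d\le8^kq^{-2}d$ walks from any vertex are not good. By Schur's test they contribute norm at most $2^{O(k)}q^{-2}$ to $W_\sigma^{3k}$. Lemma~\ref{lem:three} now gives~\eqref{eq:three}.

\emph{The error.} Since $q\ge\Delta^{k/41}$, the first bound in~\eqref{eq:three} gives $\|Y\|=O(\Delta^{-\kappa})$. Given $x$, put $\En=x^T(I-W)x$. Write $x=\lo+\hi$, where $\lo$ is the projection of $x$ onto the eigenvectors of $W$ with eigenvalue greater than $1/2$. Then $\|\hi\|^2\le2\En$ and $\lo^T(I-W)\lo\le\En$. Also $\lo=W^kx'$ for some $x'$ with $\|x'\|\le2^k\|x\|$. With $\zeta=q^{-3\gamma/4}$, the other two bounds in~\eqref{eq:three} give
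\[
|\lo^TY\lo|\le\zeta\|x\|^2,\qquad \|Y\lo\|^2\le\lo^T\Sigma\lo+\zeta\|x\|^2 .
\]

We have $I-W=\sum_eb_eb_e^T$ and $Y_\pi=\sum_{e\in\pi}\pm b_eb_e^T$ for vectors $b_e$ with $\|b_e\|^2\le128/\Delta$. Cauchy--Schwarz along each trail gives $\Sigma\preceq(256t/\Delta)(I-W)$. Therefore
\[
|x^TYx|\le\|Y\|\|\hi\|^2+2\|\hi\|\|Y\lo\|+|\lo^TY\lo|\le O(\Delta^{-\kappa})\En+\sqrt{2\zeta}\,(\En+\|x\|^2)+\zeta\|x\|^2 .
\]
Since $\sqrt{2\zeta}+\zeta\le q^{-\gamma/4}\le\Delta^{-\kappa}$, undoing the normalization proves the lemma.
\end{proof}

\begin{lemma}\label{lem:half}
Let $\Gamma$ be an unweighted loopless multigraph with $\nu$ vertices, maximum degree at most $\Delta$, and $m\ge\nu\Delta/16$ edges. In time $mq^{O(1)}$ we can find an $O(\Delta^{-\kappa})$-sparsifier of $\Gamma$ with at most $3m/4$ edges.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:decomp}, and set aside the at most $m/4$ edges between parts.

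Next, process the vertices in turn. For a vertex $v$, take the subgraph of the current graph induced by the ball of radius $3k$ around $v$. It has size $q^{O(1)}$. Find its largest subgraph of minimum degree greater than $\sqrt\Delta$, and remove the edges of that subgraph as one \emph{piece}. Theorem~\ref{thm:bss} discards at least half of the edges of each piece, with error $O(\Delta^{-1/4})$.

At the end, no ball of radius $3k$ contains a subgraph of minimum degree greater than $\sqrt\Delta$. So each ball has an orientation with out-degrees at most $\sqrt\Delta$. By Schur's test its adjacency matrix has norm at most $2\Delta^{3/4}=\rho\Delta$. Hence the remaining graph is locally sparse.

Repeatedly remove vertices of degree less than $\Delta/64$ from it, and set aside their edges. There are at most $\nu\Delta/64\le m/4$ such edges. Apply Lemma~\ref{lem:sign} to the graph $H$ that is left. Use the multipliers $1+\sigma_e$ or $1-\sigma_e$ on $H$, whichever discards more edges. The edges set aside get multiplier $1$. The pieces and $H$ have at least $m/2$ edges together, so at least $m/4$ edges are discarded.

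Shifting $x$ by a constant on each part changes neither $x^TL_\sigma x$ nor $x^TL_Hx$. With the best shifts, Cheeger's inequality bounds the last term in Lemma~\ref{lem:sign} by $2\phi^{-2}q^{-\gamma/4}x^TL_\Gamma x\le\Delta^{-\kappa}x^TL_\Gamma x$.
\end{proof}

\subsection{Removing the Weights}

Treating each weight scale separately would cost a logarithmic factor in size. We avoid this by grouping edge ends along a maximum spanning forest, a device related to those in~\cite{BK,ST}. The lemma allows for later deletions.

\begin{lemma}\label{lem:runs}
Let $\Delta\ge4$ be a power of two. Let $G$ be a multigraph with $p$ vertices, at most $m$ edges where $m\ge\Delta^7p$, and weights within a factor $2^{O(\log^2n)}$ of each other. In time $\Ot(m)$ we can compute rounded weights $\bar w_e$, an unweighted multigraph $\Gamma$ with the same edge set (loops allowed), and a \emph{support} in $E(G)$ for each vertex of $\Gamma$, such that the following hold.
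\begin{enumerate}
\item[(a)] $\Gamma$ has maximum degree at most $\Delta$, and at most $8m/\Delta$ of its vertices meet non-loop edges.
\item[(b)] Each edge lies in $O(\Delta\log^2n)$ supports.
\item[(c)] Let $G'$ be a subgraph of $G$, and let $F$ be a set of edges of $G'$ whose ends in $\Gamma$ have their supports in $G'$. Let $y_e\in[0,2\Delta]$ be multipliers on $G'$ that equal $1$ outside $F$ and define an $\alpha$-sparsifier of the subgraph $F$ of $\Gamma$, with $\alpha\le1$. Then the weights $y_e\bar w_e$ define an $O(\alpha+\Delta^{-1/2})$-sparsifier of $G'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Round each weight down to the form $a2^j$ with integers $j$ and $\Delta\le a<2\Delta$. The relative error is at most $1/\Delta$, and $O(\Delta\log^2n)$ values occur. Compute a maximum spanning forest for the rounded weights. For each value $w$, consider the forest edges $f$ with $\bar w_f\ge w$, and give them lengths $\lambda_w(f)=\sqrt{w/\bar w_f}$. For every $f$,
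\begin{equation}\label{eq:len}
\sum_{w\le\bar w_f}\lambda_w(f)\le\Delta\sum_{j\ge0}2^{-j/2}\le4\Delta .
\end{equation}

Both ends of an edge of weight $w$ lie in the same tree of this subforest. For each tree, list the ends of the edges of weight $w$ that lie in it, in depth-first order. Call the tree path between two consecutive entries a \emph{link}. Each tree edge lies on at most two links of the list. Cut the list greedily into \emph{runs}, where a run has at most $\Delta$ entries and its links have total length at most $\Delta^{-4}$. The runs are the vertices of $\Gamma$, and each edge joins the runs of its two ends. The support of a run is the union of its links. This gives (b). Each value $w$ needs one scan of the forest, which gives the running time.

Consider a run that is not last in its list. Either it has $\Delta$ entries, or its links together with the next link have length more than $\Delta^{-4}$. There are at most $2m/\Delta$ runs of the first kind. By~\eqref{eq:len}, all links have total length at most $8\Delta p$, so there are at most $8\Delta^5p\le2m/\Delta$ runs of the second kind. A list with only one run produces only loops. Every other list has at most twice as many runs as non-last runs. This gives (a).

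For (c), fix $x$, and put $a_e=\sqrt{\bar w_e}\,(x_u-x_v)$ for each edge $e=uv$ of $G'$. Give a run of weight $w$ the value $\sqrt w\,x_{u_0}$, where $u_0$ is the vertex of its first entry. For $e\in F$, let $\tilde a_e$ be the difference between the values of its two runs. For the other edges of $G'$, put $\tilde a_e=a_e$. By hypothesis, $\|\tilde a\|_y^2=(1\pm\alpha)\|\tilde a\|^2$.

Suppose that $u$ is an entry of a run whose support lies in $G'$. By Cauchy--Schwarz,
\[
w(x_u-x_{u_0})^2\le\Delta^{-4}\sum_f\lambda_w(f)a_f^2 ,
\]
where the sum is over the edges on the links of the run, with multiplicity. Summing over entries and using~\eqref{eq:len},
\[
\|a-\tilde a\|^2\le2\cdot\Delta\cdot\Delta^{-4}\cdot8\Delta\,\|a\|^2=16\Delta^{-2}\|a\|^2 .
\]
Since $y_e\le2\Delta$, we also have $\|a-\tilde a\|_y=O(\Delta^{-1/2})\|a\|$. The triangle inequality gives (c).
\end{proof}

Whenever we sparsify a subgraph of $\Gamma$, we raise all nonzero multipliers to at least $1/\Delta$. This adds at most $1/\Delta$ to the error. The multipliers are at most $2\Delta$, because weighted degrees at most double. So $O(\log n)$ successive reweightings keep all weights within a factor $2^{O(\log^2n)}$ of each other.

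\begin{proof}[Proof of Theorem~\ref{thm:static}]
Repeat the following while the current number $m$ of edges exceeds $p\alpha^{-C_1}$. Let $\Delta$ be the largest power of two with $\Delta^7\le m/p$. Then $\Delta_0\le\Delta\le q$ if $C_1$ is large. Apply Lemma~\ref{lem:runs}, and discard the loops of $\Gamma$. If they were fewer than half of the edges, apply Lemma~\ref{lem:half} to the rest, as Lemma~\ref{lem:runs}(a) permits.

Each round discards at least $m/8$ edges. By Lemma~\ref{lem:runs}(c) with $G'=G$, its error is $O((m/p)^{-\kappa/7})$. These errors form a geometric series with sum $O(\alpha^{C_1\kappa/7}/\kappa)$. For large $C_1$ the sum is at most $\alpha/2$, and the errors compound to at most $\alpha$.
\end{proof}

\section{The Dynamic Algorithm}\label{sec:dyn}

The algorithm has two steps. Step 1 maintains a sparsifier with at most $q^5n$ edges. Step 2 takes this sparsifier as its input and maintains one of linear size. Throughout, $1/\epsilon=O(\sqrt{\log n})$. When one structure passes changes to another, it passes the deletions first. A change of weight is a deletion and an insertion.

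\subsection{Step 1: Reducing to Sparse Graphs}

We use the logarithmic method~\cite{BS} twice. It stores a set of edges in $O(\log N)$ \emph{batches} $F_i$ with $|F_i|\le2^i$. To \emph{add} a set $Y$ of edges, find the least $i$ with $|Y|+\sum_{j\le i}|F_j|\le2^i$, and rebuild $F_i$ from $Y,F_0,\dots,F_i$. At least half of the new batch is new or has moved up. So the total size of all batches ever built is $O(\log N)$ times the number of edges added. Edges may be removed from batches at any time.

The next lemma is a deterministic version of the vertex refreshing of~\cite{BBG,PYZ}.

\begin{lemma}\label{lem:dynadd}
Let $d\le n$ be a power of two. Suppose that an initially empty unweighted loopless multigraph $G$ undergoes insertions and deletions, and always has maximum degree at most $d$. In $q^{O(\sqrt r)}$ amortized time per update, we can maintain a reweighted subgraph $H$ with at most $2q^4$ edges at each vertex and $\|L_H-L_G\|\le q^{-\gamma/2}d$. Its weights lie in $[1,N]$.
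\end{lemma}

\begin{proof}
If $d\le2q^4$, take $H=G$. Otherwise put $\Delta=\min(d,q^{\lceil\sqrt r\rceil})$ and $K=\Delta/q^4$. Split each vertex into $d/\Delta$ copies, created when first needed. Attach each inserted edge to copies whose degrees are less than $\Delta$. Keep the edges of the split graph in batches. When a batch $F$ is built, compute $H_F$ by Lemma~\ref{lem:add}, and record $E=KL_{H_F}-L_F$. Write $\xi=q^{-\gamma}\Delta$, so that $\|E\|\le\xi$.

To \emph{retire} a vertex from the batch is to remove all its edges from $F$ and $H_F$. Let $R$ be the set of retired vertices, and put $\omega(v)=\sum_{u\in R}E(v,u)$ for $v\notin R$. The rows of $E$ sum to zero. So the current error matrix of the batch is the principal submatrix of $E$ outside $R$, plus $\diag(\omega)$.

When an edge is deleted, we retire one of its ends from its batch. Then, as long as some $v\notin R$ has $|\omega(v)|>2\xi\lceil\lg N\rceil$, we retire $v$ and call this retirement \emph{forced}. Finally we add back the removed edges that are still in $G$. The error of every batch stays $O(\xi\log N)$.

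At most a quarter of the retirements from a batch are forced. To see this, order $R$ by time of retirement, and let $E'$ be the strictly lower triangular part of the submatrix of $E$ on $R$. Dyadic splitting writes $E'$ as a sum of $\lceil\lg N\rceil$ matrices, each a direct sum of submatrices of $E$. Hence $\|E'\mathbf 1\|^2\le\xi^2\lceil\lg N\rceil^2|R|$. The entry of $E'\mathbf 1$ at $v$ is the value of $\omega(v)$ when $v$ retired. So each forced retirement contributes more than $4\xi^2\lceil\lg N\rceil^2$ to $\|E'\mathbf 1\|^2$.

Thus an update adds $O(\Delta)$ edges on average. It takes amortized time $\Delta q^{O(1)}$. Since $|H_F|\le|F|/K$, it causes only $\Ot(\Delta/K)=\Ot(q^4)$ amortized changes to the union $G_1$ of the $H_F$. Merging the copies of each vertex gives $\|KL_{G_1}-L_G\|=\Ot(q^{-\gamma})d$. In particular, $G_1$ has maximum degree at most $2d/K$.

Apply the same construction to $G_1$ with degree bound $2d/K$, and continue until the bound is $2q^4$. There are $O(\sqrt r)$ stages. Weight the last graph by the product of the factors $K$. The total error is $\Ot(q^{-\gamma})d$, and the amortized time is $q^{O(\sqrt r)}$.
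\end{proof}

\begin{lemma}\label{lem:step1}
For a graph $G$ as in Theorem~\ref{thm:main}, we can maintain an $\epsilon$-sparsifier with at most $q^5n$ edges, and weights within a factor $2^{O(\log^2n)}$ of each other, in $q^{O(\sqrt r)}$ amortized time per update.
\end{lemma}

\begin{proof}
Round the weights down to powers of $1+\epsilon/4$. Treat each of the $\Ot(1)$ values separately, so that we may assume $G$ is unweighted. As in~\cite{BBG}, keep the edges in batches. When a batch is built, partition its edges into expanders by $O(\log N)$ applications of Theorem~\ref{thm:decomp}. These expanders have $O(n\log N)$ vertices in all. They are discarded when the batch is merged into another or rebuilt.

Let $X$ be one of the expanders, as it was when built, with degrees $d_v$. Let $B$ be the set of its edges that have since been deleted from $G$. Maintain $B^+$ by Lemma~\ref{lem:watch}, with unit charges and $\theta=1/8$. The edges outside $B^+$ are \emph{live} in $X$. When an undeleted edge enters $B^+$, we remove it from the batch and add it again; this does not put it in $B$. So every edge of $G$ is live in exactly one expander, and belongs to at most one expander of each batch.

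For each power of two $d$, consider the live edges $uv$ of $X$ with $d\le\min(d_u,d_v)<2d$. Split each vertex $v$ with $d_v\ge d$ into at most $2d_v/d$ copies of degree at most $d$, and apply Lemma~\ref{lem:dynadd} to these edges. Each of them has an end with at most two copies, so $O(q^4)|V(X)|$ edges are output. The union of all the outputs has $\Ot(q^4n)\le q^5n$ edges.

Fix $x$, and take $U$ and $\bar x$ from Lemma~\ref{lem:poin}. Live edges have both ends in $U$. So the error for one $X$ and one $d$ is at most
\[
q^{-\gamma/2}d\sum_{v\in U}\frac{2d_v}d(x_v-\bar x)^2\le8T^2q^{-\gamma/2}\,x^TL_{X\setminus B}\,x .
\]
Summing over $d$ and $X$ gives $\Ot(q^{-\gamma/2})\,x^TL_Gx\le(\epsilon/4)\,x^TL_Gx$.

A deletion affects $O(\log N)$ expanders, and by Lemma~\ref{lem:watch} it causes $\Ot(1)$ amortized additions. Each edge of a newly built batch costs $q^{O(\sqrt r)}$ amortized time. The time bound follows.
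\end{proof}

\subsection{Step 2: Reducing to Linear Size}

\begin{lemma}\label{lem:step2}
Let an initially empty graph on $n$ vertices undergo insertions and deletions. Suppose that it always has at most $q^7n$ edges, with weights within a factor $2^{O(\log^2n)}$ of each other. We can maintain an $\epsilon$-sparsifier with at most $n(\epsilon^{-C_2}+1)$ edges, where $C_2=C_2(r)$, in $q^{O(1)}$ amortized time per update.
\end{lemma}

\begin{proof}
Put $\beta_1=q^7$. While $\beta_i>\epsilon^{-C_2}$, let $\Delta_i$ be the largest power of two with $\Delta_i^7\le\beta_i$, and put $\beta_{i+1}=\beta_i/\sqrt{\Delta_i}$. For large $C_2$ this defines $S=O(\log\log n)$ \emph{stages}, with every $\Delta_i$ large. Let $J=\lceil C_2S/\epsilon\rceil\le T$. We rebuild the whole structure after every $\lfloor n/q^{43}\rfloor$ updates.

\emph{Construction.} Let $G_1$ be the graph at the time of rebuilding. Stage $i$ receives a graph $G_i$ with at most $\beta_in$ edges. Write $\Delta=\Delta_i$ and $m=\beta_in$, and compute $\Gamma$ by Lemma~\ref{lem:runs}. Give the loops of $\Gamma$ multiplier $0$. Apply Theorem~\ref{thm:decomp} to the other edges $\lg\Delta$ times, each time to the edges left between parts. The at most $m/\Delta$ edges that remain get multiplier $1$.

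The expanders obtained have at most $8(m/\Delta)\lg\Delta$ vertices in all. Sparsify each by Theorem~\ref{thm:static}, with $\alpha=\Delta^{-1/(4C_1)}$. The number of nonzero multipliers is then at most
\[
m/\Delta+8m\Delta^{-3/4}\lg\Delta\le m/\sqrt\Delta=\beta_{i+1}n .
\]
These edges, with weights $y_e\bar w_e$, form $G_{i+1}$.

\emph{Updates.} Inserted edges are kept with their own weights in a graph $Q_0$, so the graphs $G_i$ only lose edges. In stage $i$, call an edge \emph{damaged} if it has been deleted from $G_i$, or if the support of one of its ends in $\Gamma$ contains a deleted edge. A damaged edge that is still in $G_i$ gets multiplier $1$. On each expander, maintain the multipliers by Theorem~\ref{thm:repair}, with $B$ its set of damaged edges.

The first time that the multiplier of an edge changes, we delete the edge from $G_{i+1}$ if it is there. From then on we keep it in a graph $Q_i$, with weight $\bar w_e$ times its current multiplier. An edge deleted from $G_i$ is also deleted from $G_{i+1}$ and $Q_i$. The output is $G_{S+1}+Q_0+\dots+Q_S$.

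\emph{Error.} Apply Lemma~\ref{lem:runs}(c) to the current graph $G_i$, with $F$ its set of undamaged edges. By Theorem~\ref{thm:repair}, $G_{i+1}+Q_i$ is at all times an $O(\Delta_i^{-1/(4C_1)}+1/J)$-sparsifier of $G_i$. The $\beta_i$ decrease at least geometrically, and $\beta_S>\epsilon^{-C_2}$. So for large $C_2$ these errors sum to at most $\epsilon/2$, and they compound to at most $\epsilon$.

\emph{Time and size.} By Lemma~\ref{lem:runs}(a) and (b), a deletion from $G_i$ damages $O(\Delta_i^2\log^2n)$ edges. So $j$ deletions from $G_i$ cause at most $j\Delta_i^3T^{O(J)}$ work in stage $i$, and at most that many changes to $G_{i+1}$ and $Q_i$. We have
\[
\prod_i\Delta_i^3=(\beta_1/\beta_{S+1})^6\le q^{42},\qquad T^{O(JS)}=n^{o(1)},
\]
where the second bound uses $1/\epsilon=O(\sqrt{\log n})$. Hence the first $j$ updates after a rebuild cause at most $jq^{43}$ work and changes in all. In particular, the graphs $Q_i$ never have more than $n$ edges together. Since $G_{S+1}$ has at most $n\epsilon^{-C_2}$ edges, the size bound follows. A rebuild takes time $nq^{O(1)}$, which is $q^{O(1)}$ per update.
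\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Feed the output of Lemma~\ref{lem:step1} to Lemma~\ref{lem:step2}, using error $\epsilon/3$ in each. The result is an $\epsilon$-sparsifier with at most $n\epsilon^{-C}$ edges, where $C$ depends only on $r$. The amortized update time is $q^{O(\sqrt r)}=n^{O(1/\sqrt r)}$, which is $O(n^\delta)$ when $r$ is large enough. If $n$ is too small for this $r$, we output $G$ itself and increase $C$.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:bal}}

We may assume that $\iota\le1/4$, since otherwise any signs will do. Order the variables, and collect the monomials of each polynomial $g_i$ by their last variable. This gives $g_i=\sum_es_ea_{ie}$, where $a_{ie}$ depends only on the variables before $e$. Moreover, $|a_{ie}|\le\iota$ and $\sum_e|a_{ie}|\le1$.

Fix the variables in order, and maintain the potential
\[
\Phi=\sum_i\ \sum_{b=\pm1}\ \prod_{e\text{ fixed}}\Bigl(1+\frac{b\,s_ea_{ie}}{\sqrt\iota}\Bigr).
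\]
Every factor is positive. The average of $\Phi$ over the two values of the next variable equals its current value, so one of the two does not increase it. Each monomial is evaluated once, so the total time is linear.

At the end, each product is at most $2N^2$. We have $\ln(1+z)\ge z-z^2$ for $|z|\le1/2$, and $\sum_ea_{ie}^2/\iota\le1$. Therefore $b\,g_i(s)/\sqrt\iota\le\ln(2N^2)+1$ for all $i$ and both values of $b$. \qed

\end{document}
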